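# The Baum-Connes Conjecture for $SL_3(\mathbb Z)$

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove the Baum-Connes conjecture for $SL_3(\mathbb Z)$ and all its subgroups. We join the reduced $C^*$-algebra to an unconditional completion by a scale of Banach algebras. An entropy estimate shows that the obstructions to moving a $K$-theory class along this scale come from parabolic subgroups.

## 1 Introduction

For a discrete group $\Gamma$, the Baum-Connes conjecture asserts that the assembly map
$$\mu:KK^\Gamma_*(\underline E_\Gamma,\mathbb C)\longrightarrow K_*(C^*_{red}\Gamma)$$
is an isomorphism, [1]. Cuntz identified the left hand side with the strongly finite $K$-theory of $C^*_{red}\Gamma$, [6, 4.11]. In his description, the conjecture says that $K$-theory can be computed from projections whose Fourier components generate an algebra with finite support in $\Gamma$.

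The conjecture holds for groups acting properly and isometrically on a Hilbert space, [10]. By Lafforgue's work [17], it also holds for many groups with the rapid decay property. Among these are hyperbolic groups [21], lattices in Lie groups of rank one [5], and cocompact lattices in $SL_3$ and some related groups [23], [16], [4]. With coefficients it is false [11], and a counterexample without coefficients has recently been announced [22].

The group $SL_3(\mathbb Z)$ has long been the standard open case. Injectivity of $\mu$ is due to Kasparov [15]. As for surjectivity, property (T) excludes the method of [10], and solvable subgroups of exponential growth exclude rapid decay. Lafforgue has explained why strong property (T) stands in the way of the natural refinements of his method, [18].

In this article we show that $\mu$ is an isomorphism for every subgroup of $SL_3(\mathbb Z)$ (Theorem 4.5).

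By [17], it is enough to move a given class into an unconditional completion of the group algebra. We do this in finitely many small steps. At each step we meet a geometric series $\sum b^m$ that converges in the operator norm but grows slightly too fast in the unconditional norm. We expand it as a sum over paths in the group. The main estimate, Theorem 3.7, says that a path which contributes at nearly the maximal rate keeps returning to one particular rational line or plane. A first entrance decomposition then shows that the obstruction to the step is induced from the stabilizers of lines and planes, for which Kasparov's element $\gamma$ equals $1$.

The unconditional norm is constructed in section 2. It is a variant of a Calderón product [3] of $\ell^1$ with a weighted operator norm. It is chosen so that the steps of a nearly maximal path are almost independent and almost aligned. Section 3 contains the estimate, and section 4 the $K$-theory.

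Several ideas are taken from earlier work. The scale of algebras is modelled on Bost's Oka principle [2], whose relevance in higher rank was stressed in [18]. The argument with two copies in 3.6 is an entropy version of the treatment of flat triangles by Ramagge, Robertson and Steger [23], see also [16]. Lemma 3.5 adapts the recurrence argument of Eskin and Margulis [8], and the dimension argument in 3.4 is a form of escape from subvarieties [9]. The principle that an asymmetry of entropy has to be caused by unipotent elements appears in the work of Einsiedler and Lindenstrauss [7].

## 2 An unconditional norm.

We write $G=SL_3(\mathbb Z)$. Vectors in $\mathbb R^3$ are columns, covectors are rows, and $\|\cdot\|$ is the Euclidean or the operator norm. In sections 2 and 3, the letter $C$ and the symbol $O(\cdot)$ refer to absolute constants. Put
$$\ell(g)=\log\|g\|+\log\|g^{-1}\|,\qquad B_r=\{g\in G\mid \ell(g)\le r\}.$$
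Each $x\in G$ defines a norm $|u|_x=\|x^{-1}u\|$ on vectors, with dual norm $|\chi|_x=\|\chi x\|$ on covectors. Non-zero integral vectors and covectors have norm at least $1$. We have $|B_s|\le e^{Cs}$ for $s\geq 1$. Thus, if $|\cdot|_x$ is known up to a factor $e^s$, there are at most $e^{Cs}$ possibilities for $x$.

A *flag* is a pair $\xi=(v,\varphi)$ of a non-zero real vector and a non-zero real covector with $\varphi(v)=0$. Given a flag, we define
$$\beta(x)=\big(\log|v|_x,\ \log|\varphi|_x-\log|v|_x,\ -\log|\varphi|_x\big)\in\mathbb R^3,$$
$$\Lambda(x,y)=\ell(x^{-1}y)+\|\beta(y)-\beta(x)\|.$$
For the standard flag, $e^{-\beta(x)}$ is the diagonal part $a$ in the Iwasawa decomposition $x=nak$. In particular $\|\beta(y)-\beta(x)\|\le2\ell(x^{-1}y)$. A basis $f_1,f_2,f_3$ is *adapted* if $f_1\in\mathbb Rv$ and $\varphi(f_2)=0$.

Fix $r\ge2$. A *path* with $m$ steps is a sequence $x_0,\dots,x_m$ in $G$ whose *steps* $g_k=x_{k-1}^{-1}x_k$ lie in $B_r$. We always write $T=mr$. An *interval* $[i,j]$ is regarded as the path $x_i,\dots,x_j$, with its own value $(j-i)r$ of $T$. The *excess* of a path is
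$$\sum_k\Lambda(x_{k-1},x_k)-\Lambda(x_0,x_m).$$
Put $\Delta_k=\beta(x_k)-\beta(x_{k-1})$. If $\nu$ is a unit vector with $\nu_1+\nu_2+\nu_3=0$, the *deviation* of the path from $\nu$ is $\sum_k(\|\Delta_k\|-\langle\nu,\Delta_k\rangle)$. If $\nu$ is the direction of $\beta(x_m)-\beta(x_0)$ (arbitrary when this vector is $0$), the deviation is at most the excess.

Our constructions are compatible with two symmetries. *Reversal* reads a path backwards and replaces $\nu$ by $-\nu$. *Duality* is given by $g\mapsto{}^tg^{-1}$. It exchanges vectors with covectors and replaces $\nu$ by $(-\nu_3,-\nu_2,-\nu_1)$.

**Lemma 2.1** *There are at most $r^{Cm}e^{Cs}$ paths with $m$ steps, given endpoints and excess at most $s$.*

*Proof.* The singular value decomposition of $x_0^{-1}x_m$ gives an auxiliary flag $(v',\varphi')$ for which $\log(|v'|_x|\varphi'|_x)$ drops by exactly $\ell(x_0^{-1}x_m)$ from $x_0$ to $x_m$. In the $k$-th step it drops by $\ell(g_k)-s_k$, where $0\le s_k\le2r$ and $\sum s_k\le s$.

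Suppose $x_{k-1}$ is given. Choose orthonormal coordinates in which $(x_{k-1}^{-1}v',\varphi'x_{k-1})$ is proportional to the standard flag. Write $g_k$ as an upper triangular matrix $n$, with positive diagonal $d_1,d_2,d_3$, times an orthogonal matrix. Then $\|n\|\le e^{s_k}d_1$ and $\|n^{-1}\|\le e^{s_k}/d_3$. Hence $n_{12}/d_1$, $n_{13}/d_1$ and $n_{23}/d_2=-d_3(n^{-1})_{23}$ are bounded by $e^{s_k}$. So the integer parts of $s_k$ and of the $\log d_i$ determine $|\cdot|_{x_k}$ up to a factor $e^{C(s_k+1)}$. There are $O(r^3)$ choices for these integers. $\square$

**Lemma 2.2** *Let $0<\eta<1$ and $m,r\ge1/\eta$. Suppose that a path has deviation at most $\eta^2T$ from $\nu$, and put $\tau_k=\sum_{j\le k}\|\Delta_j\|$. Then $\beta(x_k)-\beta(x_0)=\tau_k\nu+O(\eta T)$, and there is an adapted basis such that, for all $k$,*
$$\Big|\sum u_if_i\Big|_{x_k}=e^{O(\eta T)}\max_i|u_i|e^{\nu_i\tau_k},\qquad |\chi|_{x_k}=e^{O(\eta T)}\max_i|\chi(f_i)|e^{-\nu_i\tau_k}.$$

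*Proof.* We have $\big\|\Delta_k-\|\Delta_k\|\nu\big\|^2=2\|\Delta_k\|(\|\Delta_k\|-\langle\nu,\Delta_k\rangle)$, so the first assertion follows from the Cauchy-Schwarz inequality.

Take the flag to be standard, and let $n_k,a_k$ be the unipotent and diagonal Iwasawa components of $x_k$. For $i<j$ let $\rho_{ij}(k)$ be the quotient of the $i$-th by the $j$-th entry of $a_k$. Up to a factor $e^{O(\eta T)}$ it is monotone in $k$. The $(i,j)$ entry of $n_k^{-1}n_{k+1}$ is bounded by $e^{Cr}\rho_{ij}(k)$.

Multiply all $n_k$ on the left by one upper unipotent matrix, so that the $(1,2)$ and $(2,3)$ entries each vanish at the end of the path where the corresponding $\rho_{ij}$ is smaller. Summing increments, we see that these entries are bounded by $e^{O(\eta T)}\rho_{ij}(k)$. Since $\rho_{13}=\rho_{12}\rho_{23}$, the increments of the $(1,3)$ entry are now bounded by $e^{O(\eta T)}\rho_{13}(k)$. We treat this entry in the same way, using a central unipotent matrix.

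We obtain an upper unipotent $n$ such that all $a_k^{-1}n^{-1}n_ka_k$ and their inverses have norm $e^{O(\eta T)}$. Suitable multiples of the columns of $n$ form the required basis. $\square$

All random variables below take finitely many values. We denote Shannon entropy by $H$ and mutual information by $\mathrm I$.

**Definition 2.3** *Fix $0<\kappa<1$. Let $F\ge0$ be a function supported in $B_r$, and let a flag be given. The score of a random path with steps $\mathbf g=(g_1,\dots,g_m)$ is*
$$\Sigma=\sum_k\mathbb E\log F(g_k)+\frac{1-\kappa}2\big(H(\mathbf g|x_0)+H(\mathbf g|x_m)\big)+\kappa H(\mathbf g)+\kappa\,\mathbb E\Lambda(x_0,x_m).$$
*The weight $w(\mathcal E)$ of a set $\mathcal E$ of paths with $m$ steps is the supremum of $e^\Sigma$ over random paths with values in $\mathcal E$. We let $\|F\|_*$ be the supremum, over all flags, of the weight of the set of all paths with one step.*

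Note that the starting point $x_0$ is random too, and that $\|F\|_*$ does not depend on $r$.

**Lemma 2.4** *(a) For any random variable $Z$, we have $\Sigma\le\mathbb E\Sigma_Z+H(Z)$, where $\Sigma_z$ is the score of the path conditioned on $Z=z$. In particular $w(\bigcup\mathcal E_i)\le\sum w(\mathcal E_i)$.*

*(b) Cut a random path at times $0=k_0<\dots<k_n=m$ into pieces with steps $\mathbf g_j$ and scores $\Sigma_j$. Then*
$$\Sigma\le\sum\Sigma_j-\kappa\Big(\sum H(\mathbf g_j)-H(\mathbf g)\Big)-\kappa\,\mathbb E\Big(\sum\Lambda(x_{k_{j-1}},x_{k_j})-\Lambda(x_0,x_m)\Big).$$
*In particular the paths with excess at least $s$ have weight at most $e^{-\kappa s}\|F\|_*^m$.*

*(c) Let $K(x,y)$ be the sum of $\prod F(g_k)$ over the paths in $\mathcal E$ from $x$ to $y$. Then $w(\mathcal E)\le e^{C\kappa T}\|K\|$, where $K$ acts on $\ell^2G$.*

*Proof.* (a) Conditioning on $Z$ lowers each entropy by at most $H(Z)$, and the coefficients of the entropies add up to $1$. For the second statement let $Z$ be an index $i$ such that the path lies in $\mathcal E_i$, and use concavity of the logarithm.

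(b) The chain rule gives $H(\mathbf g|x_0)\le\sum H(\mathbf g_j|x_{k_{j-1}})$, and similarly at the other end.

(c) Let $p$ be the law of $(x_0,x_m)$, with marginals $p_0,p_m$. Then
$$\Sigma-C\kappa T\le\mathbb E\log K(x_0,x_m)+\tfrac12\big(H(x_m|x_0)+H(x_0|x_m)\big)=\mathbb E\log\frac{K\sqrt{p_0p_m}}{p}.$$
By Jensen's inequality this is at most $\log\|K\|$. $\square$

If $\mathcal Y$ is a left invariant set of paths, we write $F_{\mathcal Y}(g)$ for the sum of $\prod F(g_k)$ over the paths in $\mathcal Y$ from $1$ to $g$.

**Proposition 2.5** *The formula $\|f\|_*=\|\,|f|\,\|_*$ defines an algebra norm on $\mathbb CG$, which is monotone in $|f|$ and invariant under the involution. It satisfies*
$$\|F\|_{C^*_{red}G}\le\|F\|_*\le e^{3r}\|F\|_1,\qquad\|F_{\mathcal Y}\|_*\le\sup_\xi w(\mathcal Y).$$

*Proof.* Homogeneity, monotonicity and symmetry are clear. The upper bound follows from $\mathbb E\log F(g)+H(g)\le\log\|F\|_1$.

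Suppose that $F'(g)=\sum_iF_i(g)$, and let $(x,y)$ be random, $g=x^{-1}y$. Given $(x,y)$, choose $i$ with probability $F_i(g)/F'(g)$. Then $\mathbb E\log F'(g)=\mathbb E\log F_i(g)+H(i|g)$. Replacing $g$ by $(g,i)$ increases each of the three entropies by $H(i|g)$. So the score is unchanged if we replace $F'$ by $F_i$ and $g$ by $(g,i)$.

For two summands, the argument of 2.4 (a) now gives the triangle inequality. Letting $i$ run through the paths in $\mathcal Y$ from $1$ to $g$ gives the bound for $F_{\mathcal Y}$. Letting $i$ run through the factorizations $g=g_1g_2$ and arguing as in 2.4 (b) gives submultiplicativity.

Finally let $\psi,\psi'\ge0$ be finitely supported unit vectors in $\ell^2G$. Give $(x,y)$ the law $\psi(x)F(x^{-1}y)\psi'(y)/A$, where $A$ is the normalizing sum. Since $\mathbb E\log\psi(x)\le-\frac12H(x)$, and likewise for $y$, we get
$$\log A\le\mathbb E\log F(g)+\tfrac12\big(H(g|x)+H(g|y)\big)\le\Sigma.$$
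This is the lower bound. $\square$

## 3 Paths and cusps.

Fix $0<\varepsilon<1$ and put $\kappa=\varepsilon/C_0$, where $C_0$ is a sufficiently large absolute constant. Throughout this section we assume that $(F,r,\lambda)$ is *admissible*, which means that
$$\lambda\ge0,\qquad \operatorname{supp}F\subset B_r,\qquad\|F\|_2\le e^{-\varepsilon r},\qquad\|F\|_*\le e^{\lambda r}.$$
Every score is then at most $\lambda T$. All estimates will be uniform in $F$, $\lambda$ and the flag.

A *cusp* is a line or a plane in $\mathbb Q^3$. Its *height* $|c|_x$ at $x\in G$ is the norm of a primitive integral vector, respectively covector, defining it.

We call a path *exceptional* if, possibly after reversal and duality, it satisfies one of the following conditions.

- (E1) $\|\beta(x_m)-\beta(x_0)\|\le\kappa T$.
- (E2) There is a primitive integral covector $\chi$ with $|\chi|_{x_k}\le e^{\kappa T}$ for all $k$, and $|\chi(v)|\ge e^{-\kappa T}|v|_{x_m}$.
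- (E3) There are a primitive integral covector $\chi$ with $|\chi|_{x_k}\le e^{\kappa T}$ for all $k$, and an integral vector $u$ with $\chi(u)\ne0$ and $|u|_{x_0},|u|_{x_m}\le e^{\kappa T}$.

**Lemma 3.1** *If $r$ and $m$ are large in terms of $\varepsilon$, the exceptional paths have weight at most $e^{(\lambda-\kappa^3/2)T}$.*

*Proof.* By 2.4 (b) we need only consider paths with excess at most $\kappa^2T$. Let $\tilde F=F_{\mathcal Y}$ be defined by the left invariant condition $\sum\ell(g_k)-\ell(g_1\cdots g_m)\le\kappa^2T$. This is the only part of the excess used in the proof of 2.1. So that lemma and the Cauchy-Schwarz inequality give $\|\tilde F\|_2\le e^{(-\varepsilon+C\kappa)T}$.

The kernel $K$ of our set of paths satisfies $K(x,y)\le\tilde F(x^{-1}y)$. By 2.4 (c) it suffices to prove $\|K\|\le e^{C\kappa T}\|\tilde F\|_2$ in each of the three cases.

In case (E1), Lemma 2.2 gives $\ell(x_0^{-1}x_m)\le C\kappa T$. We can then bound $\|K\|$ by the $\ell^1$-norm of $\tilde F$ on $B_{C\kappa T}$.

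For the other cases let $P=\mathbb Z^2\rtimes SL_2(\mathbb Z)$ be the stabilizer of the covector $(0,0,1)$, with projection $p\mapsto\bar p$ onto $SL_2(\mathbb Z)$. For each primitive covector $\psi$ choose $h_\psi\in G$ with last row $\psi$ and $\ell(h_\psi)\le C\log\|\psi\|+C$. Then $p_k=h_\chi x_kh_{\chi x_k}^{-1}$ lies in $P$, and $\ell(p_{k-1}^{-1}p_k)\le C\kappa T$. By the Euclidean algorithm, $\bar p_0^{-1}\bar p_m$ has word length at most $e^{C\kappa T}$.

We split the paths into $e^{C\kappa T}$ classes by fixing $\chi x_0$, $\chi x_m$ and $\lfloor\beta_1(x_m)\rfloor-\lfloor\beta_1(x_0)\rfloor$. In case (E3) we also fix $x_0^{-1}u$ and $x_m^{-1}u$. The kernel of a class is a direct sum over $\chi$ and $\lfloor\beta_1(x_m)\rfloor$, so we may fix these as well. Now $x_0^{-1}x_m$ determines $\bar p_0^{-1}\bar p_m$. Let $\bar F(h)$ be the $\ell^2$-norm of $\tilde F$ on the set of those $x_0^{-1}x_m$ that occur and give the value $h$. Decompose the kernel into blocks indexed by $(\bar p_0,\bar p_m)$.

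In case (E2), two endpoints in the same block have the form $y$ and $(1+z\chi)y$, with an integral vector $z\in\ker\chi$. Thus $|v-\chi(v)z|_y\le3|v|_y$, whence $|z|_y\le4e^{\kappa T}$. The block therefore has at most $e^{C\kappa T}$ non-zero columns, and its Hilbert-Schmidt norm is at most $e^{C\kappa T}\bar F(\bar p_0^{-1}\bar p_m)$.

In case (E3), the matrices $1+z\chi$ act freely on the orbit of $u$. So only one value of $x_0^{-1}x_m$ occurs in a block, and the block has norm at most $\bar F(\bar p_0^{-1}\bar p_m)$.

It remains to bound the convolution norm of $\bar F$. The virtually free group $SL_2(\mathbb Z)$ has the rapid decay property [12]: a function supported on words of length at most $n$ has convolution norm at most $Cn^C$ times its $\ell^2$-norm. Since $\|\bar F\|_2\le\|\tilde F\|_2$, the assertion follows. $\square$

We call a path an *$\eta$-seed* if one of the following holds:

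- some plane has height at most $e^{\eta T}$ at both endpoints, and $|\beta_3(x_m)-\beta_3(x_0)|\le\eta T$;
- some line has height at most $e^{\eta T}$ at both endpoints, and $|\beta_1(x_m)-\beta_1(x_0)|\le\eta T$.

**Proposition 3.2** *For every $\eta>0$ there is an integer $M=M(\varepsilon,\eta)$ with the following property. If $r,m\ge M$, the paths containing no $\eta$-seed with at least $m/M$ steps have weight at most $e^{(\lambda-1/M)T}$.*

The proof takes the next four lemmas. Consider a sequence of admissible triples, flags and random paths, with $r\to\infty$ and $m\to\infty$. We suppress the index of the sequence. We call it *extremal* if $\Sigma\ge\lambda T-o(T)$. By 2.4, an extremal sequence remains extremal under the following operations:

- passing to a subsequence;
- conditioning on events whose probabilities are bounded away from $0$;
- conditioning on a suitable value of a variable that takes $e^{o(T)}$ values;
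- restricting to $[\lfloor sm\rfloor,\lfloor s'm\rfloor]$ for fixed $0\le s<s'\le1$.

A combination of operations of the first three kinds is called a *reduction*. We write $x(s)=x_{\lfloor sm\rfloor}$, and $g_I=x(s)^{-1}x(s')$ for a fixed interval $I=[s,s']\subset[0,1]$ of positive length.

**Lemma 3.3** *For an extremal sequence the following holds.*

*(a) The expected excess is $o(T)$.*

*(b) If $y,z$ are the endpoints of the path over $I$, then*
$$H(g_I|y)+H(g_I|z)-H(g_I)\ge\varepsilon|I|T-o(T).$$

*(c) Let $W$ be a subspace of $M_3(\mathbb Q)$ depending only on the steps outside $I$. If $\mathbb P(g_I\in W)$ does not tend to $0$, then after a reduction $g_I$ always lies in one fixed value of $W$.*

*Proof.* (a) follows from 2.4 (b).

For (b) we may take $I=[0,1]$ and write $g=g_I$. By (a) and 2.1 we have $H(\mathbf g|g)=o(T)$. Moreover
$$\sum\mathbb E\log F(g_k)+\tfrac12H(\mathbf g)\le m\log\|F\|_2\le-\varepsilon T.$$
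Therefore
$$-o(T)\le\Sigma\le-\varepsilon T+\tfrac12\big(H(g|y)+H(g|z)-H(g)\big)+C\kappa T+o(T),$$
which gives (b) by the choice of $\kappa$.

For (c), Lemma 2.4 (b) gives $\mathrm I(g_I;W)=o(T)$. Put $\pi(h)=\mathbb P(h\in W)$ for $h\in G$. The data processing inequality gives
$$\mathbb E\big[1_{g_I\in W}\log(1/\pi(g_I))\big]\le\mathrm I(g_I;W)+\log2.$$
Along a subsequence we thus have $\pi(g_I)\ge e^{-o(T)}$ with probability bounded below. By sampling independent copies of $W$ we find $e^{o(T)}$ of its values whose union contains $g_I$ with probability bounded below. We condition on this event, and then on the first of these values that contains $g_I$. $\square$

Suppose now that 3.2 fails for some $\eta$. Then there is an extremal sequence in which all $\eta$-seeds have $o(m)$ steps. Among the sequences obtained from it by the four operations, choose one for which $g_{[0,1]}$ always lies in a non-random subspace $V\subset M_3(\mathbb Q)$ of the smallest possible dimension $d$. The subspace may vary along the sequence. By 3.3 (c),
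$$\mathbb P(g_I\in W)\to0\quad\text{if }\dim W<d\text{ and }W\text{ depends only on the steps outside }I.\tag{1}$$
From now on we use only reductions, and (1) remains valid after each of them.

We may assume that every path has excess $o(T)$. We may also fix the integer parts of all $\|\Delta_k\|$ and of the coordinates of $\beta(x_m)-\beta(x_0)$. By 2.2 and the Arzelà-Ascoli theorem we can then arrange that
$$\Big|\sum u_if_i\Big|_{x(s)}\approx\max_i|u_i|e^{\nu_i\tau(s)T}.\tag{2}$$
Here $\approx$ means equality up to a factor $e^{o(T)}$, uniformly. The adapted basis $f_i$ is random. The unit vector $\nu$ and the continuous nondecreasing function $\tau$ are fixed.

By 3.3 (b), $\tau$ is strictly increasing. Moreover the triple $\nu_1,\nu_2,\nu_3$ is not monotone. Indeed, two adapted bases satisfying (2) at the same point $x(0)$ differ by an upper triangular matrix with entries at most $e^{o(T)}$. So if $\nu_1\le\nu_2\le\nu_3$, then $x(0)$ determines $|\cdot|_{x(1)}$ up to $e^{o(T)}$, contrary to 3.3 (b). The opposite order is excluded by reversal. In particular $\nu_2\neq0$.

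**Lemma 3.4** *We have $d=9$.*

*Proof.* Suppose that $d<9$. Fix a small $\theta>0$ and let $s$ run through $0,\theta,\frac12,\frac12+\theta$. We have $g_{[s,1]}\in V_s:=x(s)^{-1}x(0)V$, and $V_s$ depends only on the steps before $s$. By 3.3 (c) we may assume that $g_{[s,1]}$ lies in one fixed value of $V_s$. Applying (1) to the intersection of $V_s$ with this value, we see that the two are equal with probability tending to $1$. So we may assume that each $V_s$ is non-random.

The algebra $\mathfrak A_s=\{h\in M_3(\mathbb Q)\mid hV_s\subset V_s\}$ has dimension at most $d$, since $V_s$ contains an invertible matrix. For $s=0,\frac12$ it contains the quotients $g'g^{-1}$ of any two values of $g_{[s,s+\theta]}$. By minimality of $d$ these quotients span it. Thus $\mathfrak A_0$ and $\mathfrak A_{1/2}$ are spanned by elements of $G$ of norm at most $e^{3\theta T}$. They are conjugate under every value of $g_{[0,1/2]}$, and these values lie in a single coset of $G\cap\mathfrak A_0$.

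By 3.3 (b), $g_{[0,1/2]}$ takes exponentially many values. So $\mathfrak A_0\ne\mathbb Q$. Nor is $\mathfrak A_0$ a cubic field, because a cubic field has only $O(T^2)$ units with all conjugates bounded by $e^{2T}$. By Wedderburn's theorem, $\mathfrak A_0$ therefore has a rational joint eigenvector, either on vectors or on covectors.

The corresponding joint eigenspace has dimension $1$ or $2$. It is cut out by linear equations whose matrices are $h\mp1$, with $h$ in the spanning set. By Cramer's rule it defines a cusp of height at most $e^{C\theta T}$ at $1$. Its translate by $g_{[0,1/2]}^{-1}$ comes from a joint eigenspace of $\mathfrak A_{1/2}$, and so obeys the same bound. Translating by $x(0)$, we obtain for each path a cusp of height at most $e^{C\theta T}$ at both $x(0)$ and $x(\frac12)$.

By duality we may assume that it is a plane $\chi$. By the dual form of (2), the bound holds on all of $[0,\frac12]$. If $\theta$ is small enough, each term $|\chi(f_i)|e^{-\nu_i\tau(s)T}$ with $\nu_i\ne0$ is exponentially small at $s=\frac14$. But $|\chi|_{x(1/4)}\ge1$.

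If $\nu_3\neq0$, it follows that $\nu_1=0$ and $|\chi(v)|\ge e^{-o(T)}|v|_{x(1/2)}$. The first half of every path then satisfies (E2), which by 3.1 contradicts extremality. So $\nu_3=0$. For small $\theta$ the first half of every path is then an $\eta$-seed, again a contradiction. $\square$

Let $J$ be an interval, and let $\chi,u$ be a unit covector and a unit vector. The possible values $g$ of $g_J$ with $|\chi gu|\le e^{-10|J|T}$ span a proper subspace of $M_3(\mathbb Q)$, since the determinant of any nine of them is an integer of absolute value less than $1$. So (1) gives
$$\mathbb P\big(|\chi g_Ju|\le e^{-10|J|T}\big)\to0\quad\text{if }\chi,u\text{ depend only on the steps outside }J.\tag{3}$$

By reversal and duality we may assume $\nu_1\le\nu_3<\nu_2$. Put $a=\nu_3-\nu_1\ge0$ and $b=\nu_2-\nu_3>0$. Let $N_s=e^{-\nu_3\tau(s)T}|\cdot|_{x(s)}$. For $I=[s,s']$ let $N_I$ be the norm whose unit ball is the convex hull of the unit balls of $N_s$ and $N_{s'}$. Then
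$$N_I\Big(\sum u_if_i\Big)\approx\max\big(e^{-a\tau(s')T}|u_1|,\ e^{b\tau(s)T}|u_2|,\ |u_3|\big).\tag{4}$$
For $s=s'$ this is also the formula for $N_s$. We let $N_I^1$ be the multiple of $N_I$ whose unit ball has volume $1$, and we write
$$[\chi,u]_s=\frac{|\chi(u)|}{|\chi|_{x(s)}|u|_{x(s)}}.$$

**Lemma 3.5** *Fix $I$ and $\theta>0$. With probability tending to $1$, every non-zero integral vector $u$ satisfies $N^1_I(u)\ge e^{-2\theta T}$.*

*Proof.* If $a=0$, then $N_I\approx N_s$ and there is nothing to prove. Let $a>0$.

By (2), for $s<1$ the line through $x(s)^{-1}f_1$ is exponentially close to the line most contracted by $g_{[s,1]}^{-1}$. The exponent is locally uniform in $s$. Use this at the right end of a very short interval $J$ starting at $s$, and apply (3). We obtain, for each $\theta'>0$,
$$\mathbb P\big([\chi,f_1]_s\le e^{-\theta'T}\big)\to0\quad\text{if }s<1\text{ and }\chi x(s)\text{ depends only on the steps before }s.\tag{5}$$
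In the same way, for $s>0$ the line through $x(s)^{-1}f_2$ is approximated using the steps before $s$. So (5) holds for $f_2$ if $s>0$ and $\chi x(s)$ depends only on the steps after $s$.

Choose intervals $I_t$, $0\le t\le t_0$, with $\tau(I_t)=[\tau_0-t/b,\tau_0+t/a]$ and $I_{t_0}=I$. Let $e^{\psi(t)T}$ be the smallest norm of a non-zero integral vector or covector for $N^1_{I_t}$. When $t$ increases by $h$, the norms of $f_1,f_2,f_3$ are multiplied by
$$e^{-hT/3},\quad e^{-hT/3},\quad e^{2hT/3},$$
up to $e^{o(T)}$. Also $\psi(0)\ge-o(1)$.

Fix a grid of mesh $h\le\theta/10$ in $[0,t_0]$. If $\psi(t_0)<-2\theta$, there is a grid point $t$ with $\psi(t+h)\le-\theta<\psi(t)$. It suffices to show that, for each grid point, this has probability tending to $0$. Write $I_t=[s,s']$, so that $s>0$ and $s'<1$. Rescale the $f_i$ to have norm $1$ for $N_{I_t}$. Then $f_1,f_3$ have norm $\approx1$ for $N_{s'}$, and $f_2,f_3$ have norm $\approx1$ for $N_s$.

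Consider a vector or covector attaining the minimum at $t+h$. Its norm at $t$ is at most $e^{(\psi(t)+h)T}$. Up to sign it is the only primitive one of its kind with this property, since the vector product of two would have norm less than $e^{\psi(t)T}$. So its translates by $x(s)^{-1}$ and $x(s')^{-1}$ are determined by the steps in $I_t$. Moreover its norm does not increase from $t$ to $t+h$.

Suppose it is a covector $\chi$. Then $\chi(f_1)$ and $\chi(f_2)$ are exponentially smaller than $\chi(f_3)$. By (5) at $s'$, this has probability tending to $0$.

Suppose it is a vector $u=\sum u_if_i$. Then $u_3$ is exponentially smaller than $\max(|u_1|,|u_2|)$. If $|u_1|\ge|u_2|$, let $\tilde f_2$ be the approximation to $f_2$ obtained from the steps before $s$, and put $\chi=\det(u,\tilde f_2,\cdot)$. Then $\chi(f_1)$ is exponentially smaller than $\chi(f_3)$, and (5) applies at $s'$. If $|u_2|\ge|u_1|$, we use the approximation to $f_1$ from the steps after $s'$, and (5) for $f_2$ at $s$. $\square$

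**Lemma 3.6** *There is $\theta>0$, depending only on $\varepsilon$, with the following property. Let $I=[s,s']$ have length at least $\frac13$, and put $q=b(\tau(s')-\tau(s))$. After a reduction there are a unit covector $\chi$ and a unit vector $u$, depending only on $g_I$, such that*

- *the line through $x(s')^{-1}v$ is within $e^{-\theta T+o(T)}$ of $\ker\chi$;*
- *the line through $x(s)^{-1}v$ is within $e^{-\min(\theta,q)T+o(T)}$ of $\mathbb Ru$.*

*Proof.* Write $y=x(s)$, $z=x(s')$, $g=g_I$ and $p=a(\tau(s')-\tau(s))$. After rescaling the basis, the norms $N_s$, $N_{s'}$, $N_I$ are, up to $\approx$, maximum norms with the respective weights
$$(1,1,1),\qquad(e^{-pT},e^{qT},1),\qquad(e^{-pT},1,1).$$

The norms $N_I(y\,\cdot)$ and $N_I(z\,\cdot)$ depend only on $g$. Round them, up to a bounded factor, to points $n_y,n_z$ of a fixed uniformly discrete net in the space of Euclidean norms. The unit ball of $N_I$ is, up to $\approx$, obtained from that of $N_s$ by stretching along $v$ by $e^{pT}$. Hence $H(n_y|y)=o(T)$.

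If $g,g'$ give the same pair $(n_y,n_z)$, then $g'g^{-1}$ has bounded operator norm for $n_y$. By 3.5 and Minkowski's second theorem, there are only $e^{o(T)}$ such elements of $G$, with probability tending to $1$. Thus
$$H(n_y)+H(n_z)\ge H(g)-o(T).\tag{6}$$

Let $(y',z')$ be a copy of $(y,z)$ that is conditionally independent given $g$. Translate its flag and its basis by $yy'^{-1}=zz'^{-1}$. We obtain a flag $(v',\varphi')$ and a basis $f_i'$ adapted to it, in which the three norms have the same weights as above. So $f_1'=\sum h_if_i$ with
$$|h_1|\le e^{o(T)},\qquad|h_2|\le e^{-(p+q)T+o(T)},\qquad|h_3|\approx e^{-pT}[\varphi,v']_{s'}.\tag{7}$$
Call the two copies *transversal* if $[\varphi,v']_{s'}$ and $[\varphi',v]_{s'}$ are both at least $e^{-\theta T}$. Let $\pi$ be the probability that this fails.

Suppose the copies are transversal. The plane spanned by $v,v'$ contains $f_3+(h_2/h_3)f_2$. Replacing $f_3$ by this vector changes the formulas for $N_s,N_{s'}$ by at most $e^{C\theta T}$. The weights of $N_{s'}$ are nondecreasing in the order $f_1,f_3,f_2$. So, as in the discussion after (2), $N_s$ and the flag $\mathbb Rv\subset\mathbb Rv+\mathbb Rv'$ determine $N_{s'}$ up to $e^{C\theta T}$. Thus $(y,y')$ leaves at most $e^{C\theta T}$ possibilities for $g$.

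Similarly, $\ker\varphi\cap\ker\varphi'$ is spanned by a vector $f_2+hf_1$ with $|h|\le e^{(p+\theta)T+o(T)}$. Up to $e^{C\theta T}$, the unit ball of $N_I$ is obtained from that of $N_{s'}$ by stretching along this line by $e^{qT}$. Thus $(z,z')$ leaves at most $e^{C\theta T}$ possibilities for $n_z$.

It follows that $H(g|y,y')$ and $H(n_z|z,z')$ are at most $R:=C(\theta+\pi)T+o(T)$. Conditional independence gives
$$2\,\mathrm I(g;y|n_y)\ge\mathrm I(g;y,y'|n_y)\ge H(g)-H(n_y)-R,$$
$$2\,\mathrm I(g;z)\ge\mathrm I(g;z,z')\ge H(n_z)-R.$$
Also $\mathrm I(g;y)=H(n_y)+\mathrm I(g;y|n_y)-o(T)$. Together with (6) this yields
$$H(g|y)+H(g|z)-H(g)=H(g)-\mathrm I(g;y)-\mathrm I(g;z)\le C(\theta+\pi)T+o(T).$$

We take $\theta$ to be a sufficiently small multiple of $\varepsilon$. By 3.3 (b), $\pi$ is then bounded away from $0$. By symmetry, so is the probability that $[\varphi',v]_{s'}\le e^{-\theta T}$. For each $g$, fix the value of the second copy that makes this event most likely, and let $\chi,u$ be the normalizations of $\varphi z'$ and $y'^{-1}v$. Conditioning on the event gives the first assertion. The second follows from (7) with the two copies exchanged. $\square$

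*Proof of 3.2.* Apply 3.6 to $[\frac12,1]$ to obtain $u$, and then to $[0,s]$ to obtain $\chi$, where $s<\frac12$. Put $J=[s,\frac12]$. Since $x(s)^{-1}v=g_Jx(\frac12)^{-1}v$, we always have
$$|\chi g_Ju|\le e^{(|J|-\min(\theta,q))T+o(T)},\qquad q=b(\tau(1)-\tau(\tfrac12)).$$
If $s$ was chosen close enough to $\frac12$, this contradicts (3). $\square$

We can now prove the main estimate. Given $R\ge1$, we say that a path *visits* the cusp $c$ at time $k$ if $|c|_{x_k}\le R$. We call the path *cuspidal* if some cusp is visited in every subinterval of $[0,m]$ of length $m/10$, while any two visits to any other cusp are less than $m/10$ apart. The first cusp is then called *dominant*. These notions are left invariant and do not involve the flag.

**Theorem 3.7** *There are $\delta>0$, $r_0$ and $m_0$ depending only on $\varepsilon$, and for each $r\ge r_0$ a number $R$, such that the following holds. If $(F,r,\lambda)$ is admissible, $m\ge m_0$, and $\mathcal Y$ is the set of non-cuspidal paths with $m$ steps, then*
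$$\|F_{\mathcal Y}\|_*\le e^{(\lambda-2\delta)rm}.$$

*Proof.* Let $\eta$ be a sufficiently small absolute multiple of $\kappa^2$, and put $\eta'=\eta/\kappa$. Take $M\ge1/\eta$ so large that 3.1 and 3.2 apply when $r,m\ge M$, and that $1/M\le\kappa^3/2$. Put $\theta=1/(1000M)$ and $R=e^{M^2r}$. Fix a flag.

Call an interval with $n\ge M$ steps *bad* if it is exceptional or contains no $\eta$-seed with at least $n/M$ steps. If the bad intervals of a path cover at least $\theta m$ steps, then some disjoint family of them covers at least $\theta m/2$ steps. There are at most $3^m$ such families. By 2.4, these paths have weight at most $3^me^{(\lambda-\theta/2M)T}$. The paths with excess at least $\theta\eta^2T$ have weight at most $e^{(\lambda-\kappa\theta\eta^2)T}$. For large $r$, the sum of the two weights is at most $e^{(\lambda-2\delta)T}$ with $\delta=\delta(\varepsilon)>0$.

By 2.5 it remains to show that any other path is cuspidal, if $m$ is large. Let $\nu$ be the direction of $\beta(x_m)-\beta(x_0)$. Call an interval with $n\ge M$ steps *crooked* if its deviation from $\nu$ exceeds $\eta^2nr$. The crooked intervals cover at most $2\theta m$ steps.

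Call an interval with $M^2$ steps *clean* if it has no step in common with a bad or crooked interval. The union of the bad and crooked intervals has at most $3\theta m$ steps and at most $3\theta m/M$ components. So every interval of length $m/100$ contains a clean one. An interval with at least $M$ steps that has a step in common with a clean interval is not exceptional, and 2.2 applies to it with our $\nu$.

*The direction.* Each clean interval contains an $\eta$-seed $[i,j]$ with $j-i\ge M$. Since (E1) fails for this seed, 2.2 gives $\nu_3=O(\eta')$ if its cusp is a plane, and $\nu_1=O(\eta')$ if it is a line. These cannot both occur. By duality and reversal we may assume that the cusps of all these seeds are planes, and that
$$\nu_1\le-\tfrac12,\qquad\nu_2\ge\tfrac12,\qquad\nu_3=O(\eta').$$

*Seeds persist.* Let $\chi$ be the plane of such a seed $[i,j]$, and put $T_k=(k-i)r$. We claim that for $j\le k\le m$
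$$|\chi(v)|\le e^{\eta T_k}|v|_{x_k}\qquad\text{and}\qquad|\chi|_{x_l}\le e^{C\eta'T_k}\quad(i\le l\le k).\tag{8}$$
The first inequality implies the second. Indeed, apply 2.2 to $[i,k]$. The first term in the formula for $|\chi|_{x_l}$ increases with $l$, and at $l=k$ it is $e^{O(\eta T_k)}|\chi(v)|/|v|_{x_k}$. The second term decreases, and the third varies by a factor at most $e^{C\eta'T_k}$. These two are therefore controlled by $|\chi|_{x_i}$.

For $k=j$ the first inequality holds because $|\chi|_{x_j}\le e^{\eta T_j}$. Suppose (8) holds for some $k<m$. Since $C\eta'\le\kappa$ and (E2) fails for $[i,k]$, we get $|\chi(v)|\le|v|_{x_k}\le e^r|v|_{x_{k+1}}$. This proves (8) by induction. So $\chi$ has height $e^{O(\eta'T)}$ from time $i$ to the end of the path.

*Uniqueness.* Let $\chi$ come from a clean interval within the first $m/100$ steps. We claim that no other cusp $c$ has height $e^{O(\eta'T)}$ at two times that are $m/25$ or more apart.

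Otherwise, by 2.2 for the whole path, the same kind of bound holds between these times. So it holds for both $\chi$ and $c$ on an interval $[k,k']$ of length at least $m/40$. Let $u$ be a primitive vector spanning $c$ if $c$ is a line, and spanning $c\cap\ker\chi$ if $c$ is a plane. Then $u$ too has norm $e^{O(\eta'T)}$ on $[k,k']$.

Neither half of $[k,k']$ satisfies (E1). So at its midpoint the first two terms in the formulas of 2.2, for both $u$ and $\chi$, are at most $e^{-\kappa T/200+O(\eta'T)}$. By integrality the third terms are at least $e^{-O(\eta T)}$. Hence $\chi(u)\ne0$, and $[k,k']$ satisfies (E3). This is a contradiction.

An interval of length $m/10$ contains a clean interval in its first $m/100$ steps. By (8) and uniqueness, the plane of its seed is $\chi$. At the start of that seed the height of $\chi$ is at most $R$. Finally $R\le e^{\eta T}$ for large $m$, so uniqueness also excludes two distant visits to another cusp. $\square$

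## 4 Applications to the Baum-Connes conjecture

Let $\Gamma$ be a subgroup of $G\times\mathbb Z$. The factor $\mathbb Z$ will allow us to work with $K_1$ only. The group $\Gamma$ acts on the cusps through $G$. Let $\gamma\in KK^\Gamma(\mathbb C,\mathbb C)$ be the restriction of Kasparov's element for $SL_3(\mathbb R)\times\mathbb R$. We use the following results.

- (K1) The element $\gamma$ is idempotent. The map $\mu$ is injective, with image $\gamma K_*(C^*_{red}\Gamma)$, [15].
- (K2) Kasparov's element is preserved under pullback along a homomorphism of almost connected groups with amenable kernel and closed image, [15, 5.9]. It equals $1$ for $PGL_2(\mathbb C)$, [14].
- (L) Let $\mathcal A\subset C^*_{red}\Gamma$ be an involutive Banach algebra completion of $\mathbb C\Gamma$ whose norm depends monotonically on the absolute values of the coefficients. Then $\mu$ factors through an isomorphism onto $K_*(\mathcal A)$, [17], see also [19, 1.6].
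- (U) Every homotopy invariant, stable, split exact functor from separable $\Gamma$-$C^*$-algebras to abelian groups factors uniquely through $KK^\Gamma$. Natural transformations between such functors commute with the action of $KK^\Gamma$, [25], [20].

The stabilizer of a line or a plane in $SL_3(\mathbb R)\times\mathbb R$ maps to $PGL_2(\mathbb C)$ with amenable kernel and closed image. So by (K2), $\gamma$ restricts to $1$ on the stabilizer $\Gamma_c$ of each cusp.

Assume that $\Gamma$ has a finite symmetric generating set $S\ni1$. Choose $L\ge1$ such that the image of $S$ in $G$ lies in $B_L$. For a finitely supported function $f$ from $\Gamma$ to a $\Gamma$-$C^*$-algebra $A$, let $\|f\|$ be its norm in $A\rtimes_r\Gamma$. Put
$$|f|(g)=\sum_{n\in\mathbb Z}\|f(g,n)\|\quad(g\in G),\qquad\|f\|_*=\|\,|f|\,\|_*.$$
Then $\|f\|\le\|f\|_*$. With $\varepsilon$ and $\kappa$ as in section 3, we define
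$$\|f\|_{\lambda,k}=\max\big(e^{2\varepsilon Lk}\|f\|,\ e^{-\lambda Lk}\|f\|_*\big).$$

Let $\mathcal A_\lambda(\Gamma,A)$ consist of the elements of $A\rtimes_r\Gamma$ of the form $\sum_{k\ge0}f_k$, with $\operatorname{supp}f_k\subset S^k$ and $\sum\|f_k\|_{\lambda,k}<\infty$. With the infimum of these sums as norm, it is a Banach algebra in which the finitely supported functions are dense. For a subgroup $P$ and a $P$-algebra $A$, we define $\mathcal A_\lambda(P,A)$ in the same way using the sets $S^k\cap P$. We abbreviate $\mathcal A_\lambda=\mathcal A_\lambda(\Gamma,\mathbb C)$. Restriction to $P$ decreases all the norms involved, so $\mathcal A_\lambda(P,\mathbb C)=\mathcal A_\lambda\cap C^*_{red}P$.

Recall that the relative group $K_0(\mathcal A_\lambda,C^*_{red}\Gamma)$ is represented by pairs of finitely generated projective $\mathcal A_\lambda$-modules together with an isomorphism over $C^*_{red}\Gamma$, [13, II.2, II.3]. There is an exact sequence
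$$K_1(\mathcal A_\lambda)\longrightarrow K_1(C^*_{red}\Gamma)\xrightarrow{\ \partial\ }K_0(\mathcal A_\lambda,C^*_{red}\Gamma).$$

**Lemma 4.1** *Let $x\in K_1(C^*_{red}\Gamma)$ satisfy $\gamma x=0$. If $\partial x$ is a sum of classes coming from the groups $K_0(\mathcal A_\lambda(\Gamma_c,\mathbb C),C^*_{red}\Gamma_c)$, then $\partial x=0$.*

*Proof.* For each subgroup $P$ consider the functor $A\mapsto K_0(\mathcal A_\lambda(P,A),A\rtimes_rP)$. It is homotopy invariant and split exact, because both algebras turn homotopies into homotopies and split extensions into split extensions.

It is also stable. If $u$ is a unitary representation of $P$ on a Hilbert space $\mathcal H$, the substitution $f(g)\mapsto f(g)(1\otimes u_g)$ is isometric for all our norms. It replaces the action on $\mathcal K(\mathcal H)$ by the trivial one. For the trivial action, stability follows from continuity of $K$-theory.

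By (U), $\gamma$ acts on all these groups, compatibly with $\partial$ and with the inclusions $\Gamma_c\subset\Gamma$. It acts as the identity for $\Gamma_c$. So $\partial x=\gamma\partial x=\partial\gamma x=0$. $\square$

For the rest of the section, constants $C$ may depend on all the data, but not on summation indices.

Let $\lambda>0$, and let $a\in M_n(\mathbb C\Gamma)$ be invertible over $\mathcal A_\lambda$. Write $a^{-1}-a^{-2}=\sum h_k$ as in the definition of $\mathcal A_\lambda$. Put $h=\sum_{k\le k_0}h_k$ and
$$b=1-a+aha=-a\Big(\sum_{k>k_0}h_k\Big)a.$$
Then
$$1-b=a(1-ha)=(1-ah)a.\tag{9}$$
The support of $b$ lies in $S^{k_1}$, where $k_1-k_0$ is constant. Put $r=Lk_1$. As $k_0\to\infty$, the two formulas for $b$ give $\|b\|_*=o(e^{\lambda r})$ and $\|b\|=o(e^{-2\varepsilon r})$. Also $\|\,|b|\,\|_2\le C\sqrt r\,\|b\|$.

Choose an absolute constant $C_1$ with $e^{-C_1r}|B_r|\le e^{-5r}$ for all $r\geq 2$, and put
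$$F=|b|+e^{-C_1r}1_{B_r}.$$
We fix $k_0$ so large that $r\ge r_0$, that $(F,r,\lambda)$ is admissible, and that $\|b\|\le\frac12e^{-2\varepsilon r}$. Let $\delta$ and $R$ be as in 3.7.

Let $\Phi$ be the finite set of cusps of height at most $R$ at $1$. Thus $c$ is visited at $x$ exactly when $x^{-1}c\in\Phi$. Let $\mathcal D\subset M_\Phi(M_n(C^*_{red}\Gamma))$ be the subalgebra of matrices whose $(c,c')$ entry is supported in $\{g\mid gc'=c\}$. Conjugation by a diagonal matrix of group elements turns $\mathcal D$ into a direct sum of matrix algebras over algebras $C^*_{red}\Gamma_c$. Restricting the entries to these supports defines a conditional expectation $E$ onto $\mathcal D$. It preserves the matrices over each $\mathcal A_{\lambda'}$.

Let $U$ be the row $(1,\dots,1)$ indexed by $\Phi$. The map $f\mapsto E(U^*fU)$ is unital and completely positive. For $|\zeta|\,\|b\|<1$ the real part of $(1-\zeta b)^{-1}$ is at least $\frac12$. The same is therefore true for
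$$Y(\zeta)=E\big(U^*(1-\zeta b)^{-1}U\big)=\sum Y_m\zeta^m.$$
So $Y(\zeta)$ has an inverse $D(\zeta)=\sum D_m\zeta^m$ of norm at most $2$, and Cauchy's estimate gives
$$\|Y_m\|\le\|b\|^m,\qquad\|D_m\|\le2\|b\|^m.\tag{10}$$
We write $Y=Y(1)$ and $D=D(1)$. These are mutually inverse elements of $\mathcal D$.

**Lemma 4.2** *There are matrices $V,W$ over $C^*_{red}\Gamma$ such that*
$$D,\quad aV,\quad VD,\quad DW,\quad Wa,\quad a^{-1}-VDW$$
*all have entries in $\mathcal A_{\lambda-\delta}$.*

*Proof.* We expand $b^m$ as a sum over paths in $\Gamma$ starting at $1$, a path contributing $b(g_1)\cdots b(g_m)$ at its endpoint. We apply the terminology of section 3 to the image of the path in $G$.

The entries of $Y_m$ are sums over paths with a marked cusp that is visited at times $0$ and $m$. The matrix indices record the position of this cusp relative to the endpoints. Matrix multiplication concatenates paths with the same marked cusp. So for $m\geq1$, $-D_m$ is the sum over the marked paths that visit their cusp only at times $0$ and $m$.

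Define
$$\sum Q_i\zeta^i=(1-\zeta b)^{-1}UD(\zeta),\qquad\sum Q'_i\zeta^i=D(\zeta)U^*(1-\zeta b)^{-1}.$$
Then $Q_i$ counts the marked paths with $i$ steps whose only visit is at the end, and $Q_i'$ those whose only visit is at the start. Put
$$V_0=\sum_{i\le j}Q_iY_j,\qquad W_0=\sum_{i\le j}Y_jQ_i'.$$
Thus $V_0$ counts the marked paths that end with a visit and make their first visit in the first half. We claim that, for large $m$, every cuspidal path with $m$ steps has coefficient $0$ in each of the series
$$D,\quad(1-b)V_0,\quad V_0D,\quad DW_0,\quad W_0(1-b),\quad(1-b)^{-1}-V_0DW_0.\tag{11}$$

For $D$, the marked cusp would have to be dominant and would then have further visits.

The coefficient of a marked path in $(1-b)V_0$ is its coefficient in $V_0$, minus that of the path with its first step removed. Both are $1$ if the marked cusp is dominant, and both are $0$ otherwise.

The series $V_0D$ counts the marked paths that make their first visit at some time $i$ and stop at the first visit at a time $\ge2i$. Since $m\ge2i$, the marked cusp would be dominant. But then $i\le m/10$ and $m\le2i+m/10$, which is impossible. The series $DW_0$ and $W_0(1-b)$ are treated symmetrically.

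Finally $V_0DW_0=(V_0D)Y(DW_0)$ counts a path once for each cusp with the following property: if its first visit is at $i$ and its last visit at $m-j$, then it is visited in $[2i,m-2j]$. For a cuspidal path, exactly the dominant cusp has this property. This proves the claim.

The coefficient of any path in (11) is $O(m)$. By 3.7, the term of degree $m$ in each series has $\|\cdot\|_*$-norm at most $C(m+1)e^{(\lambda-2\delta)rm}$. By (10), its operator norm is at most $C(m+1)^C2^{-m}e^{-2\varepsilon rm}$. It is supported in $S^{k_1m}$. So the matrices (11) have entries in $\mathcal A_{\lambda-\delta}$.

We put $V=(1-ha)V_0$ and $W=W_0(1-ah)$. The assertion follows from (9) and the identity $(1-ha)(1-b)^{-1}(1-ah)=a^{-1}-h$. $\square$

Put $\sigma=\min(\frac1{10},\delta/C_1)$ and $\delta'=\sigma\delta/2$. These numbers depend only on $\varepsilon$.

**Lemma 4.3** *Let $Z\in M_\Phi(M_n(C^*_{red}\Gamma))$ satisfy $E(Z)=0$. If $DZ$ and $ZD$ have entries in $\mathcal A_{\lambda-\delta}$, then $Z$ has entries in $\mathcal A_{\lambda-\delta'}$.*

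*Proof.* Put $R_l=(\sum_{i\ge l}Y_i)D$ and $R_l'=D\sum_{i\ge l}Y_i$. These equal $1$ for $l=0$ and tend to $0$. Telescoping $R_lZR_l'$ gives
$$Z=\sum_{l\ge0}\big(Y_l(DZ)R_l'+R_{l+1}(ZD)Y_l\big).$$
We treat the first summands. The second ones are treated in the same way, with the order of the factors reversed.

For $l\ge1$ we have $R_l'=-\sum_{i<l\le i+j}D_jY_i$. Write $DZ=\sum q_k$, where $q_k$ is supported in $S^{k_1k}$, $E(q_k)=0$, and
$$\sum e^{2\varepsilon rk}\|q_k\|<\infty,\qquad\|q_k\|_*\le Ce^{(\lambda-\delta)rk}.$$
We have to sum the terms $Y_lq_kD_jY_i$, which are supported in $S^{k_1m}$ for $m=l+k+j+i$. By (10), their operator norms multiplied by $e^{2\varepsilon rm}$ are summable. It is therefore enough to show
$$\|Y_lq_kD_jY_i\|_*\le Cm\,e^{(\lambda-2\delta')rm}.$$

If $k+j\ge\sigma m$, this follows from the bound for $q_k$ together with $\|Y_i\|_*\le Ce^{\lambda ri}$ and $\|D_j\|_*\le Ce^{(\lambda-\delta)rj}$.

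Let $k+j\le\sigma m$. Then $l,i\ge2m/5$, since $0<l-i\le j$. By the definition of $F$, the entries of $q_kD_j$ are pointwise bounded by $Cm\,e^{C_1r(k+j)}F^{*(k+j)}$. Moreover $E(q_kD_j)=0$, so the marked cusp of $Y_l$ differs from that of $Y_i$.

Our term is thus bounded by $Cm\,e^{\delta rm}$ times a sum of products $\prod F(g_s)$. The sum is over paths that visit one cusp at times $0,l$ and a different cusp at times $m-i,m$. These paths are not cuspidal, and 3.7 gives the required bound. $\square$

**Proposition 4.4** *Let $\lambda>0$, and let $x\in K_1(C^*_{red}\Gamma)$ satisfy $\gamma x=0$. If $x$ comes from $K_1(\mathcal A_\lambda)$, then it comes from $K_1(\mathcal A_{\lambda-\delta'})$.*

*Proof.* By density, $x$ is represented by a matrix $a$ as above. Write $\mathcal R=\mathcal A_{\lambda-\delta'}$ and $N=n|\Phi|$. The relative class $\partial x$ is given by the map $a:\mathcal R^n\to\mathcal R^n$.

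Consider maps between finitely generated projective right $\mathcal R$-modules that become invertible over $C^*_{red}\Gamma$. They are injective. By Schanuel's lemma, two such maps with isomorphic cokernels become isomorphic after adding identity maps, and so define the same relative class. We will present $\operatorname{coker}a$ by a map defined over $\mathcal D\cap M_N(\mathcal R)$.

Put $X=WaV$. By 4.2, the matrices
$$DX=(DW)(aV),\qquad XD=(Wa)(VD),\qquad X-XDX=Wa(a^{-1}-VDW)aV$$
have entries in $\mathcal A_{\lambda-\delta}$. Left multiplication by $Wa$ and by $VD$ gives mutually inverse isomorphisms
$$\operatorname{coker}a\cong a^{-1}\mathcal R^n/\mathcal R^n\ \cong\ (X\mathcal R^N+\mathcal R^N)/\mathcal R^N.\tag{12}$$
Indeed, modulo matrices over $\mathcal R$ we have
$$W\equiv X(DW),\qquad VDX\equiv a^{-1}(aV),\qquad VDW\equiv a^{-1},\qquad XDX\equiv X.$$

Put $X_0=E(X)$. Since $E$ is a $\mathcal D$-bimodule map, 4.3 applies to $X-X_0$, which therefore has entries in $\mathcal R$. So we may replace $X$ by $X_0$ in (12). Moreover $DX_0$, $X_0D$ and $X_0-X_0DX_0$ lie in $\mathcal D\cap M_N(\mathcal R)$. Consequently
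$$\iota=\begin{pmatrix}D\\1-X_0D\end{pmatrix},\qquad p=\iota\,\begin{pmatrix}X_0&1\end{pmatrix}=\begin{pmatrix}DX_0&D\\X_0-X_0DX_0&1-X_0D\end{pmatrix}$$
are defined over this algebra.

Since $\begin{pmatrix}X_0&1\end{pmatrix}\iota=1$, the matrix $p$ is idempotent, and $\iota:\mathcal R^N\to p\mathcal R^{2N}$ has an inverse given by a matrix over $\mathcal D$. Multiplication by $\begin{pmatrix}X_0&1\end{pmatrix}$ identifies the cokernel of $\iota$ with the right hand side of (12).

Thus $\partial x$ comes from $K_0(\mathcal D\cap M_N(\mathcal R),\mathcal D)$. This group is a finite direct sum of groups $K_0(\mathcal A_{\lambda-\delta'}(\Gamma_c,\mathbb C),C^*_{red}\Gamma_c)$. By 4.1 we get $\partial x=0$. $\square$

Iterating this step gives our main result.

**Theorem 4.5** *For every subgroup $\Gamma$ of $SL_3(\mathbb Z)$, the Baum-Connes map*
$$\mu:KK_*^\Gamma(\underline E_\Gamma,\mathbb C)\longrightarrow K_*(C^*_{red}\Gamma)$$
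*is an isomorphism.*

*Proof.* By (K1) we have to show that $\gamma$ acts as the identity. By (K2), the element $\gamma$ for $\Gamma\times\mathbb Z$ is pulled back from $\Gamma$. It therefore acts diagonally on
$$K_1(C^*_{red}(\Gamma\times\mathbb Z))=K_1(C^*_{red}\Gamma)\oplus K_0(C^*_{red}\Gamma).$$
The action of $\gamma$ is also compatible with inclusions of subgroups. So it suffices to consider a finitely generated $\Gamma\subset G\times\mathbb Z$ and a class $x\in K_1(C^*_{red}\Gamma)$ with $\gamma x=0$, and to show that $x=0$.

Represent $x$ by a matrix $a$ over $\mathbb C\Gamma$. Choose a matrix $a'$ over $\mathbb C\Gamma$ with $\|1-aa'\|\le\frac12$, so that
$$a^{-1}=\sum_ja'(1-aa')^j.$$
In this series the supports grow linearly, the operator norms decay exponentially, and the $\ell^1$-norms grow at most exponentially. Choose first $\varepsilon$ small and then $\lambda$ large. By 2.5, $a$ is then invertible over $\mathcal A_\lambda$.

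The number $\delta'$ depends only on $\varepsilon$. So finitely many applications of 4.4 show that $x$ comes from $K_1(\mathcal A_\lambda)$ for some $\lambda\le0$. This algebra embeds continuously in the completion of $\mathbb C\Gamma$ for $\|\cdot\|_*$, to which (L) applies. Hence $x$ lies in the image of $\mu$, and $x=\gamma x=0$. $\square$

By [6, 4.11], it follows that the natural map $K^{sfin}_*(C^*_{red}\Gamma)\to K_*(C^*_{red}\Gamma)$ is an isomorphism for all these groups. For $SL_3(\mathbb Z)$ itself, the left hand side of the conjecture was computed by Sánchez-García [24], and we obtain

**Corollary 4.6** *We have $K_0(C^*_{red}SL_3(\mathbb Z))\cong\mathbb Z^8$ and $K_1(C^*_{red}SL_3(\mathbb Z))=0$.*

The argument does not give the conjecture with arbitrary coefficients, since admissibility of $F$ uses that the operator norm controls the $\ell^2$-norm of the coefficients. Nor does it cover $SL_n(\mathbb Z)$ for $n\ge4$, where some cusp stabilizers have property (T) and the proof of 4.1 breaks down.

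## References

[1] P. Baum, A. Connes and N. Higson, Classifying space for proper actions and $K$-theory of group $C^*$-algebras, Contemp. Math. 167 (1994).

[2] J.-B. Bost, Principe d'Oka, $K$-théorie et systèmes dynamiques non commutatifs, Invent. Math. 101 (1990).

[3] A. P. Calderón, Intermediate spaces and interpolation, the complex method, Studia Math. 24 (1964).

[4] I. Chatterji, Property (RD) for cocompact lattices in a finite product of rank one Lie groups with some rank two Lie groups, Geom. Dedicata 96 (2003).

[5] I. Chatterji and K. Ruane, Some geometric groups with rapid decay, Geom. Funct. Anal. 15 (2005).

[6] J. Cuntz, Noncommutative simplicial complexes and the Baum-Connes conjecture, Geom. Funct. Anal. 12 (2002).

[7] M. Einsiedler and E. Lindenstrauss, Symmetry of entropy in higher rank diagonalizable actions and measure classification, J. Mod. Dyn. 13 (2018).

[8] A. Eskin and G. Margulis, Recurrence properties of random walks on finite volume homogeneous manifolds, in: Random Walks and Geometry, de Gruyter, 2004.

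[9] A. Eskin, S. Mozes and H. Oh, On uniform exponential growth for linear groups, Invent. Math. 160 (2005).

[10] N. Higson and G. Kasparov, $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space, Invent. Math. 144 (2001).

[11] N. Higson, V. Lafforgue and G. Skandalis, Counterexamples to the Baum-Connes conjecture, Geom. Funct. Anal. 12 (2002).

[12] P. Jolissaint, Rapidly decreasing functions in reduced $C^*$-algebras of groups, Trans. Amer. Math. Soc. 317 (1990).

[13] M. Karoubi, $K$-Theory. An Introduction, Springer, 1978.

[14] G. Kasparov, Lorentz groups: $K$-theory of unitary representations and crossed products, Dokl. Akad. Nauk SSSR 275 (1984).

[15] G. Kasparov, Equivariant $KK$-theory and the Novikov conjecture, Invent. Math. 91 (1988).

[16] V. Lafforgue, A proof of property (RD) for cocompact lattices of $SL(3,\mathbb R)$ and $SL(3,\mathbb C)$, J. Lie Theory 10 (2000).

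[17] V. Lafforgue, $K$-théorie bivariante pour les algèbres de Banach et conjecture de Baum-Connes, Invent. Math. 149 (2002).

[18] V. Lafforgue, Propriété (T) renforcée et conjecture de Baum-Connes, in: Quanta of Maths, Clay Math. Proc., Amer. Math. Soc., 2010.

[19] V. Lafforgue, Banach $KK$-theory and the Baum-Connes conjecture, Proc. ICM Beijing 2002, arXiv:math/0304342.

[20] R. Meyer, Equivariant Kasparov theory and generalized homomorphisms, $K$-Theory 21 (2000).

[21] I. Mineyev and G. Yu, The Baum-Connes conjecture for hyperbolic groups, Invent. Math. 149 (2002).

[22] OpenAI, An irrational-trace counterexample to reduced Baum-Connes, preprint, September 2026.

[23] J. Ramagge, G. Robertson and T. Steger, A Haagerup inequality for $\tilde A_1\times\tilde A_1$ and $\tilde A_2$ buildings, Geom. Funct. Anal. 8 (1998).

[24] R. Sánchez-García, Bredon homology and equivariant $K$-homology of $SL(3,\mathbb Z)$, J. Pure Appl. Algebra 212 (2008).

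[25] K. Thomsen, The universal property of equivariant $KK$-theory, J. Reine Angew. Math. 504 (1998).
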